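\documentclass[reqno,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\cD}{\overline{D}}
\newcommand{\cDv}{\overline{D^\vee}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inte}{int}

\title{Positive representations and fibered domains of discontinuity}
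\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $\Theta$-positive representation of a closed surface group, the quotient of every domain of discontinuity defined by a balanced thickening is a smooth fiber bundle over the surface. This was conjectured by Guichard and Wienhard, and was known for deformations of generalized Fuchsian representations. Our proof is uniform, and covers in particular the exceptional components in $\SO(p,p+1)$. The structure group is compact, the fiber is the same as in the Fuchsian case, and one principal bundle describes all the domains of a given representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $S$ be a closed oriented surface of genus at least $2$, with fundamental group $\Gamma$. A quasi-Fuchsian representation of $\Gamma$ acts properly on the complement of a Jordan curve in $\mathbb{CP}^1$, and the quotient consists of two copies of $S$.

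\medskip

Guichard and Wienhard \cite{GWDod}, and then Kapovich, Leeb and Porti \cite{KLPDod}, extended this construction to a $\Theta$-Anosov representation $\rho:\Gamma\to G$ with limit map $\xi:\partial\Gamma\to\F_\Theta$. A \emph{balanced thickening} attaches to each flag $x\in\F_\Theta$ a compact subset $K_x$ of a flag manifold $X$, and $\Gamma$ acts properly and cocompactly on
$$\Omega_\rho=X\setminus\bigcup_{x\in\partial\Gamma}K_{\xi(x)}.$$
The quotient need not fiber over $S$. Gromov, Lawson and Thurston found counterexamples in $\SO(1,4)$, with a wild knot as limit set \cite{GLT}.

\medskip

Guichard and Wienhard conjectured that the quotient does fiber when $\rho$ lies in a higher rank Teichm\"uller space, see \cite[Conjecture 13]{Wie} and the introduction of \cite{AMTW}. The known such spaces consist of $\Theta$-positive representations \cite{GWPos,GLW,BGLPW}, up to a compact factor in the case of Hermitian groups that are not of tube type. In this paper we prove the conjecture for all of these representations.

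\medskip

Davalo \cite[Theorem 1.7 and Corollary 1.8]{Dav} used nearly geodesic immersions to prove it for metric thickenings, in the components that contain a generalized Fuchsian representation. He also described the fiber and the structure group. Independently, Alessandrini, Maloni, Tholozan and Wienhard \cite{AMTW} treated all balanced thickenings in the same components, and thereby settled a conjecture of Dumas and Sanders \cite{DS}. Some of the fibers were later determined by Hart \cite{Hart}.

Both proofs start from a domain that is invariant under $\SL(2,\R)$. As both papers point out, this leaves out the exceptional components in $\SO(p,p+1)$ found by Collier \cite{Col}, which for $p=2$ are the Gothen components. For $p=2$ the domain in $\mathbb{RP}^3$ was shown to fiber by Collier, Tholozan and Toulisse \cite{CTT}, see also \cite{Dav2}. We know of no earlier result for the exceptional components when $p\geq3$.

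\subsection{Fibration of the domains.}

Let $\iota:\SL(2,\R)\to G$ be the $\Theta$-principal homomorphism, $C$ its centralizer, which is compact, and $\eta:\partial\Hyp\to\F_\Theta$ the associated circle of flags. We set
$$H=\iota(\SL(2,\R))\,C,\qquad H_o=\iota(\SO(2))\,C.$$
The complement of $\bigcup_xK_{\eta(x)}$ in $X$ fibers $H$-equivariantly over $\Hyp$. Its fiber is a closed $H_o$-manifold $B$, that we call the \emph{model fiber}.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $\rho:\Gamma\to G$ be any $\Theta$-positive representation. There is a principal $H_o$-bundle $P\to S$ such that for every $G$-manifold $X$ with a balanced thickening, the quotient $\Omega_\rho/\rho(\Gamma)$ is diffeomorphic to the associated bundle $P\times_{H_o}B$. The resulting fibration lifts to a smooth $\Gamma$-equivariant fibration $\Omega_\rho\to\widetilde S$.
\end{thm}

Here $X$ can be a flag manifold of $G$, of its complexification, or any closed $G$-manifold satisfying the two axioms of Definition \ref{defn:thick}. The proof uses neither the classification of positive structures nor that of the components of positive representations. The bundle $P$ is constructed as a reduction of the flat bundle of $\rho$. We do not compute its characteristic classes in terms of Higgs bundles.

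\subsection{Half-spaces and walls.}

Cut $S$ along a simple closed curve. On the remaining surface, whose fundamental group is free, $\rho$ can always be deformed to a generalized Fuchsian representation. The difficulty is to cut $\Omega_\rho/\rho(\Gamma)$ accordingly, along an embedded hypersurface that fibers over the curve and can be followed along the deformation.

For this we need half-spaces in $X$ that are nested whenever the corresponding half-planes of $\Hyp$ are. In projective spaces and spheres, Burelle and Treib \cite{BT1,BT2} used explicit half-spaces with this property, defined by quadrics or by sign variation. We have no such formula for a general thickening. Instead we obtain half-spaces from a Lyapunov function, for a preorder generated by elements of $G$ that compress a diamond (Proposition \ref{prop:half}). This is the main new step.

\subsection{Applications.}

The first application removes the assumption on the component from \cite[Corollary 1.8]{Dav}. Recall that a Weyl orbit of simple roots $\Theta'$ has a normalized coroot $\tau_{\Theta'}$, which defines a flag manifold $\F_{\tau_{\Theta'}}$.

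\begin{cor}[Corollary \ref{cor:pencil}]
Let $G$ be simple, center-free and different from $\PSL(2,\R)$, and let $\Theta'\subset\Theta$ be a Weyl orbit of simple roots. Every $\Theta$-positive representation is the restricted holonomy of a $(G,\F_{\tau_{\Theta'}})$-structure on a non-empty fiber bundle over $S$, whose fiber is the base of the $\Theta$-principal pencil.
\end{cor}

Theorem \ref{thm:intro} also passes to Anosov deformations in larger groups (Corollary \ref{cor:large}). This covers all quasi-positive representations into complex groups, and maximal representations into groups that are not of tube type.

\section{Positivity in flag manifolds.}\label{sec:pos}

In this section we recall the facts on positivity that we use, and we study the semigroup of elements that compress a diamond.

Throughout the paper $G$ is a connected linear Lie group. It is an almost direct product of a simple group with a $\Theta$-positive structure and of a compact group, which may be trivial. The compact factor acts trivially on the flag manifold $\F_\Theta$. We denote by $p^+,p^-\in\F_\Theta$ the standard pair of transverse flags and by $L$ its stabilizer. The unipotent radical $U$ of the stabilizer of $p^+$ acts simply transitively on the flags transverse to $p^+$.

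\subsection{Contracting sequences.}\label{subsec:contr}

A sequence $(g_n)$ in $G$ is \emph{$(x,y)$-contracting} if it converges to the constant $x\in\F_\Theta$, uniformly on compact sets of flags transverse to $y\in\F_\Theta$. We use two standard consequences of the Cartan decomposition \cite[Section 4]{KLPAn}. First, $(g_n^{-1})$ is then $(y,x)$-contracting. Second, if the diameter of $g_nO$ tends to $0$ for some non-empty open set $O$, then $(g_n)$ has a contracting subsequence. In particular, if $g_nO\to x$ and $g_n^{-1}O'\to y$ for non-empty open sets $O,O'$, then $(g_n)$ is $(x,y)$-contracting.

\subsection{Diamonds and the principal circle.}

Let $\Hyp$ be the upper half-plane, with base-point $o=i$. Consider the elements of $\SL(2,\R)$:
$$\phi_r=\begin{pmatrix}e^{r/2}&0\\0&e^{-r/2}\end{pmatrix},\quad
\psi_v=\begin{pmatrix}\cosh\frac v2&\sinh\frac v2\\ \sinh\frac v2&\cosh\frac v2\end{pmatrix},\quad
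\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Conjugation by $\sigma$ inverts $\phi_r$ and $\psi_v$. We use the same letters for their images under $\iota$.

A positive structure is given by an open convex cone in $\mathfrak u_\alpha$ for each $\alpha\in\Theta$, well defined up to sign. We fix these signs. We will use the following results of Guichard and Wienhard \cite[Theorems 1.3--1.5 and Sections 5--7]{GWPos}.

\begin{itemize}
\item[(P1)] The cones define an open semigroup $U^{>0}\subset U$ with $U^{>0}\,\overline{U^{>0}}\subset U^{>0}$. The \emph{diamond} $D=U^{>0}p^-$ is a connected component of the set of flags transverse to $p^+$ and $p^-$.
\item[(P2)] The centralizer of $(\phi_r)$ in $G$ is $L$, and $\phi_r$ is $(p^+,p^-)$-contracting as $r\to+\infty$. Moreover $\iota\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)\in U^{>0}$ for $x>0$.
\item[(P3)] The centralizer $C$ of $\iota$ is compact. It lies in the stabilizer $L_D$ of $D$ in $L$, and $L_D/C$ is contractible: it is identified with the product of the cones.
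\end{itemize}

The \emph{principal circle} is the $\iota$-equivariant map $\eta:\partial\Hyp\to\F_\Theta$ with $\eta(\infty)=p^+$ and $\eta(0)=p^-$. It is fixed pointwise by $C$. Note that $\sigma^2\in C$, so $\iota(h)C$ makes sense for $h\in\PSL(2,\R)$.

The opposite diamond is $D^\vee=\sigma D$. It equals $(U^{>0})^{-1}p^-$, as both sets are the component containing $\eta(-1)$. Hence $L_D$ is also the stabilizer of $D^\vee$ in $L$, and it is normalized by $\sigma$. By the semigroup property every flag in $D$ is transverse to every flag in $D^\vee$. Moving a pair of flags by a small element of $G$, we deduce that
\begin{equation}\label{eq:transv}
D\text{ is transverse to }\cDv,\quad\text{and}\quad D^\vee\text{ is transverse to }\cD.
\end{equation}

We define the \emph{compression semigroup}
$$G^+=\lbrace g\in G\mid g\cD\subset D,\ g^{-1}\cDv\subset D^\vee\rbrace.$$
It is open, and invariant under left and right multiplication by $L_D$. It is also invariant under the anti-automorphism $g\mapsto g^*=\sigma g^{-1}\sigma^{-1}$.

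\subsection{Positive maps and frames.}

An $n$-tuple of flags, $n\geq3$, is \emph{positive} if it has the form
$$g\cdot(p^+,\,p^-,\,w_1p^-,\,w_1w_2p^-,\dots,\,w_1\cdots w_{n-2}p^-),\qquad g\in G,\ w_i\in U^{>0}.$$
If each $w_i$ ranges over all $w\in U$ with $wp^-$ transverse to $p^-$, this formula defines a principal $L$-bundle over the space of pairwise transverse $n$-tuples. By (P1), the positive $n$-tuples therefore form one connected component of that space. It is the component containing the images under $\eta$ of cyclically ordered tuples.

A map from a subset of $\partial\Hyp$ with at least three points to $\F_\Theta$ is \emph{positive} if it sends cyclically ordered tuples to positive tuples.

We fix a hyperbolic metric on $S$, so that $\Gamma\subset\PSL(2,\R)$. By \cite[Theorem A]{GLW}, a $\Theta$-positive representation $\rho:\Gamma\to G$ is $\Theta$-Anosov. Its continuous equivariant limit map $\xi:\partial\Hyp\to\F_\Theta$ is positive for a suitable choice of the signs of the cones, and we always make this choice. The Anosov property gives, for $\gamma_n\in\Gamma$ and $x,y\in\partial\Hyp$:
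\begin{equation}\label{eq:anosov}
\gamma_no\to x,\ \gamma_n^{-1}o\to y\quad\Longrightarrow\quad(\rho(\gamma_n))\text{ is }(\xi(x),\xi(y))\text{-contracting}.
\end{equation}
By (P2), the same implication holds for $\iota$ and $\eta$, for sequences in $\SL(2,\R)$.

\medskip

An oriented geodesic $\ell$ of $\Hyp$ goes from $\ell^-$ to $\ell^+$. We write $\bar\ell$ for the opposite geodesic, and $I_\ell\subset\partial\Hyp$ for the closed arc going from $\ell^-$ to $\ell^+$ in the positive direction. For the geodesic $\ell_0$ from $0$ to $\infty$ this arc is $[0,\infty]$.

\begin{defn}
Let $\zeta:\Lambda\to\F_\Theta$ be a positive map, and suppose that $\ell^\pm\in\Lambda$. A \emph{frame} of $\ell$ is an element $g\in G$ such that
$$gp^\pm=\zeta(\ell^\pm),\qquad\zeta(\Lambda\cap\inte I_\ell)\subset gD,\qquad\zeta(\Lambda\setminus I_\ell)\subset gD^\vee.$$
\end{defn}

\begin{lem}\label{lem:frames}
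The frames of $\ell$ form a coset $\Fr(\ell)\in G/L_D$, which varies continuously along paths of positive maps, and $\Fr(\bar\ell)=\Fr(\ell)\sigma$. If $I_{\ell'}\subset\inte I_\ell$, then $\Fr(\ell)^{-1}\Fr(\ell')\subset G^+$.
\end{lem}

\begin{proof}
Consider a path of positive maps $\zeta_t$ and a path $g_t$ with $g_tp^\pm=\zeta_t(\ell^\pm)$. By (P1), if one $g_t$ is a frame then all of them are. For the map $\eta$, the element $\iota(h)$ is a frame of $h\ell_0$. When $\Lambda$ is finite we can join $\zeta$ to $\eta_{|\Lambda}$, so frames exist. The condition at any one point of $\Lambda\setminus\lbrace\ell^\pm\rbrace$ already determines $g$ modulo $L_D$. This gives the first sentence for every $\Lambda$.

Suppose that $I_{\ell'}\subset\inte I_\ell$. Then $\zeta$ sends $(\ell^+,\ell^-,\ell'^-,\ell'^+)$ to a quadruple $g\cdot(p^+,p^-,w_1p^-,w_1w_2p^-)$, and $g\in\Fr(\ell)$. Since $(U^{>0})^*p^+=\sigma D^\vee=D$, we can write $w_2p^-=w^*p^+$ with $w\in U^{>0}$. The element $w^*$ fixes $p^-$, maps $D$ into itself, and satisfies $(w^*)^{-1}p^+\in D^\vee$. Testing at the point $\ell^+$, we see that $gw_1w^*\in\Fr(\ell')$.

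By \eqref{eq:transv} the set $w^*\cD\subset\cD$ is transverse to $p^+$, so it lies in $\overline{U^{>0}}p^-$. Hence $w_1w^*\cD\subset D$ by (P1). The element $(w_1w^*)^*$ also lies in $U^{>0}(U^{>0})^*$, so it too maps $\cD$ into $D$. These two inclusions say that $w_1w^*\in G^+$.
\end{proof}

Applied to $\eta$, the lemma shows that $\psi_v\in G^+$ for $v>0$. The next lemma uses a Hilbert-type metric on $D$, in the spirit of \cite{Zim,GLW}.

\begin{lem}\label{lem:contr}
Let $Q\subset G^+$ be compact. Let $g_n$ be a product of elements of $G^+\cup L_D$, in which the number of factors from $Q$ tends to infinity with $n$. Then a subsequence is $(x,y)$-contracting, where $x$ is a limit of points of $g_nD$ and $y$ is a limit of points of $g_n^{-1}D^\vee$. In particular $x\in\cD$ and $y\in\cDv$.
\end{lem}

\begin{proof}
Let $\mathbf h$ be the generator of $(\phi_r)$. For a transverse pair $(x,y)=g(p^+,p^-)$, set $\mathbf h(x,y)=\Ad_g\mathbf h$. For fixed $x$, this identifies the flags transverse to $x$ with an affine space directed by the nilradical of the stabilizer of $x$. The Killing form identifies this nilradical with $T_x^*\F_\Theta$. A non-zero vector $\mathrm v\in T_x\F_\Theta$ thus defines a non-constant affine function on the flags transverse to $x$, up to an additive constant.

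For $x\in D$, let $\lVert\mathrm v\rVert$ be the oscillation of this function on $\cDv$. By \eqref{eq:transv} this is a continuous Finsler metric on $D$. For $g\in G^+\cup L_D$, the norm $\lVert g\cdot\mathrm v\rVert$ is the oscillation of the same function on $g^{-1}\cDv$. A non-constant affine function has no local extremum. Hence $L_D$ preserves the norm, and $G^+$ strictly decreases the norm of non-zero vectors.

Choose $\epsilon>0$ such that $Q'=\psi_{-\epsilon}Q\subset G^+$. Over the compact set $Q'\cD\subset D$, the map $\psi_\epsilon$ multiplies norms by at most some $c<1$. So every element of $Q$ is $c$-Lipschitz on $D$, and the Lipschitz constant of $\psi_1g_n$ tends to $0$. These maps send $D$ into the compact set $\psi_1\cD\subset D$, where our metric is comparable to a Riemannian metric on $\F_\Theta$. Hence $\psi_1g_n$, and so $g_n$, shrinks a small ball, and a subsequence is $(x,y)$-contracting. The description of $x$ and $y$ follows because $D$ contains a flag transverse to $y$, and $D^\vee$ a flag transverse to $x$.
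\end{proof}

\section{Thickenings and the model fibration.}

In this section we isolate the properties of thickenings that we need, and we describe the domain associated to the principal circle.

\subsection{Balanced thickenings.}

\begin{defn}\label{defn:thick}
Let $X$ be a closed manifold with a smooth action of $G$. A \emph{balanced thickening} is a $G$-equivariant family $(K_x)_{x\in\F_\Theta}$ of compact subsets of $X$ such that:
\begin{itemize}
\item[(T1)] if $x$ and $y$ are transverse, then $K_x\cap K_y=\emptyset$;
\item[(T2)] if $(g_n)$ is $(x,y)$-contracting, $a_n\to a$ and $g_na_n\to a'$ in $X$, then $a\in K_y$ or $a'\in K_x$.
\end{itemize}
\end{defn}

The balanced thickenings of type $\Theta$ of Kapovich, Leeb and Porti satisfy these axioms: (T1) is a consequence of slimness and (T2) of fatness \cite[Sections 3 and 6]{KLPDod}.

We fix a balanced thickening. For $E\subset\F_\Theta$ we write $K_E=\bigcup_{x\in E}K_x$. A compact subgroup of $G$ is transitive on $\F_\Theta$, so the set $\lbrace(x,a)\mid a\in K_x\rbrace$ is compact. Hence $K_E$ is compact when $E$ is. By \eqref{eq:anosov} and (T2), the group $\Gamma$ acts properly on $\Omega_\rho=X\setminus K_{\xi(\partial\Hyp)}$. In the same way $H$ acts properly on $\Omega_\eta=X\setminus K_{\eta(\partial\Hyp)}$.

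\subsection{The model fiber.}

The group $H$ acts on $\Hyp$, with $C$ acting trivially, and the stabilizer of $o$ is $H_o$. For flag manifolds the following is due to \cite{AMTW}, see also \cite{Abels}. We include a proof from the axioms.

\begin{prop}
There is a smooth $H$-equivariant map $\pi:\Omega_\eta\to\Hyp$. For any such map, $B=\pi^{-1}(o)$ is a closed manifold and $[h,b]\mapsto hb$ is a diffeomorphism $H\times_{H_o}B\to\Omega_\eta$.
\end{prop}

\begin{proof}
We first check that $H$ acts cocompactly. By Tietze's theorem and averaging, there is a continuous $\SO(2)$-equivariant map $\kappa:X\to T_o\Hyp$ that sends $K_{\eta(x)}$ to the unit vector pointing towards $x$, for all $x$. A point $a\in\Omega_\eta$ defines a vector field $ho\mapsto h\cdot\kappa(\iota(h)^{-1}a)$ on $\Hyp$. By (T2), outside a large disk this field is close to the unit field pointing towards $o$, so it has a zero. Every orbit in $\Omega_\eta$ therefore meets the compact set $\kappa^{-1}(0)\subset\Omega_\eta$.

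Let $\chi\geq0$ be smooth, compactly supported in $\Omega_\eta$ and positive on $\kappa^{-1}(0)$. In the hyperboloid model, let $\pi(a)$ be the radial projection of $\int_H\chi(h^{-1}a)\,ho\,\mathrm dh$. This map is smooth and equivariant.

Any equivariant map $\pi$ is a submersion, and identifies $\Omega_\eta$ with $H\times_{H_o}B$. The space $B/H_o=\Omega_\eta/H$ is compact, so $B$ is compact.
\end{proof}

We fix any such map $\pi$. The manifold $B$ may be disconnected or empty.

\subsection{The space of flow lines.}\label{subsec:N}

Let $X^*=X\setminus(K_{p^+}\cup K_{p^-})$. The flow $(\phi_r)$ is proper on $X^*$ by (T2), hence free. We get a smooth principal $\R$-bundle $\pr:X^*\to N$, and both $L$ and $\sigma$ act on $N$.

The map $(r,v)\mapsto\phi_r\psi_vo$ is a diffeomorphism $\R^2\to\Hyp$. So $(r,v,b)\mapsto\phi_r\psi_vb$ is a diffeomorphism $\R^2\times B\to\Omega_\eta$. Together with (T1), this shows that each flow line of $X^*$ contains exactly one point of
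$$Z=K_{\eta(-1)}\cup\lbrace\psi_vb\mid v\in\R,\ b\in B\rbrace\cup K_{\eta(1)}.$$
By (T2), $\psi_vB$ accumulates only on $K_{\eta(\pm1)}$ as $v\to\pm\infty$. Hence $Z$ is compact and $\pr:Z\to N$ is a homeomorphism. We identify $N$ with $Z$. This is compatible with the actions of $C$ and $\sigma$, and it makes $(\psi_v)$ act continuously on $N$.

We also fix a smooth $C$-invariant function $\tau:X^*\to\R$ such that $\tau(\phi_ra)=\tau(a)+r$ and $\tau_{|B}=0$. To obtain one, extend the section $B$ of $\pr$ over the submanifold $\pr(B)$ to a global section, and average the resulting function over $C$. The levels of $\tau$ are compact, so by (T2) we have $\tau(a)\to\pm\infty$ as $a$ approaches $K_{p^\pm}$.

\section{Nested half-spaces.}

In this section we construct a smooth half-space in $X$ that is compressed by a given compact subset of $G^+$.

To a continuous $C$-invariant function $u:B\to\R$ we associate the compact set $\Hs(u)$ and the open set $\Hs^\circ(u)$:
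$$\Hs(u)=K_{\eta([0,\infty])}\cup\lbrace\phi_r\psi_vb\mid v\geq u(b)\rbrace,$$
$$\Hs^\circ(u)=K_{\eta((0,\infty))}\cup\lbrace\phi_r\psi_vb\mid v>u(b)\rbrace.$$
Both are invariant under $C$ and $(\phi_r)$. We say that $u$ is \emph{odd} if $u(\sigma b)=-u(b)$. In this case $\Hs^\circ(u)$ is the complement of $\sigma\Hs(u)$.

\subsection{A stable neighborhood.}

The following lemma concerns the whole semigroup. This uniformity will let us choose $V$ before the compact set $Q$ in Section \ref{sec:walls}.

\begin{lem}\label{lem:stable}
Let $E\subset D$ be compact. There is a compact $C$-invariant neighborhood $V$ of $K_E$, disjoint from $K_{\cDv}$, such that $gV\cap\sigma V=\emptyset$ for all $g\in G^+\cup L_D$.
\end{lem}

\begin{proof}
We may assume that $E$ is $C$-invariant. The compact sets $K_E$ and $K_{\cDv}$ are disjoint by \eqref{eq:transv}. If no small invariant neighborhood works, there are $g_n\in G^+\cup L_D$ and $a_n\in X$ such that $a_n\to a\in K_x$ for some $x\in E$, and $g_na_n\to a'\in K_{\sigma E}$.

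Pick $k\in G$ with $k\eta(1)=x$. The set $\cD$ is transverse to $\eta(-1)$, and $k^{-1}\cDv$ is transverse to $\eta(1)$. So $k\psi_v\cD\to x$ and $\psi_{-v}k^{-1}\cDv\to\eta(-1)$ as $v\to+\infty$. Thus $q=k\psi_v$ lies in $G^+$ for some large $v$, and $q\eta(1)=x$.

The limit of $q^{-1}a_n$ lies in $K_{\eta(1)}$, which is invariant under $(\psi_v)$. If integers $m_n$ tend to infinity slowly enough, the points $a_n'=\psi_{-m_n}q^{-1}a_n$ still accumulate only on $K_{\eta(1)}$. By Lemma \ref{lem:contr}, a subsequence of $(g_nq\psi_1^{m_n})$ is $(x',y')$-contracting, with $x'\in\cD$ and $y'\in\cDv$. It sends $a_n'$ to $g_na_n$. As $K_{\eta(1)}\cap K_{y'}=\emptyset$, axiom (T2) gives $a'\in K_{x'}$. This contradicts (T1), since $\sigma E\subset D^\vee$.
\end{proof}

\subsection{A Lyapunov function.}

\begin{prop}\label{prop:half}
Let $V$ be as in Lemma \ref{lem:stable}. For every compact set $Q\subset G^+$ there is a smooth, odd, $C$-invariant function $u:B\to\R$ such that
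$$V\subset\Hs^\circ(u)\qquad\text{and}\qquad Q\,\Hs(u)\subset\Hs^\circ(u).$$
\end{prop}

We will use Nachbin's separation theorem \cite[Chapter I]{Nac}. It states that if $\preceq$ is a preorder with closed graph on a compact Hausdorff space and $z'\not\preceq z$, then some continuous non-decreasing function with values in $[0,1]$ equals $0$ at $z$ and $1$ at $z'$.

\begin{proof}
Enlarging $Q$, we assume that $\psi_1\in Q=CQC=Q^*$. The compact set $E'=Q\cD\subset D$ contains $\eta(1)$, and $Q^{-1}\cDv=\sigma E'$. Consider the compact $C$-invariant subsets of $N$:
$$A^+=\pr(V\cup K_{E'}),\qquad A^-=\sigma A^+.$$

We define two kinds of \emph{steps} in $N$. A \emph{slide} goes from $z\in Z$ to $\psi_vz$, where $v\geq0$. A \emph{jump} goes from $\pr(a)$ to $\pr(qa)$, where $q\in Q$ and $a,qa\in X^*$. A \emph{chain} is a finite concatenation of steps. The group $C$ sends chains to chains, and $\sigma$ does so while reversing their direction. If there is a chain from $\pr(a)$ to $\pr(a')$, then $a'=ga$ for some $g\in G^+\cup L_D$.

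Let $N^+$ be the set of endpoints of chains starting in $A^+$. Then $N^-=\sigma N^+$ is the set of origins of chains ending in $A^-$.

\medskip

\emph{Step 1: $N^+$ and $N^-$ are disjoint.} Let $g\in G^+\cup L_D$. By Lemma \ref{lem:stable}, $gV$ misses $\sigma V$. The set $gK_{E'}\subset K_D$ misses $\sigma V\cup\sigma K_{E'}$. The set $g^{-1}\sigma K_{E'}\subset K_{D^\vee}$ misses $V$. So no chain goes from $A^+$ to $A^-$.

\medskip

\emph{Step 2: consider chains from $z_n$ to $z_n'$, with $z_n\to z\notin N^-$ and $z'_n\to z'\notin N^+$. Then their number of jumps is bounded, and there is a chain from $z$ to $z'$.}

Call a pair of points of $N$ \emph{degenerate} if the first lies in $A^-$ or the second lies in $A^+$. We examine three kinds of limits.

\begin{itemize}
\item[(a)] A limit of slides is a slide or is degenerate. Indeed, if the parameter $v$ is unbounded, we apply (T2) to $\psi_v$.
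\item[(b)] A limit of jumps is a jump or is degenerate. To see this, suppose that the jumps are given by $a_n\to a\in X$ and $q_n\to q$. If $a,qa\in X^*$ the limit is a jump. If $a\in K_{p^\pm}$, then $qa\in K_{E'}\subset X^*$, so the limit ends in $A^+$. If $qa\in K_{p^\pm}$, then $a\in\sigma K_{E'}$, so the limit starts in $A^-$.
\item[(c)] Take chains that start and end with a jump, and whose number of jumps tends to infinity. Any limit of their pairs of extremities is degenerate. Indeed, the extremities, seen in $Z$, are related by elements $g_n$ to which Lemma \ref{lem:contr} applies. These satisfy $g_nD\subset\phi_\R E'$ and $g_n^{-1}D^\vee\subset\phi_\R\sigma E'$. A subsequence is thus $(x,y)$-contracting, with $x\in\phi_\R E'\cup\lbrace p^\pm\rbrace$ and $y\in\phi_\R\sigma E'\cup\lbrace p^\pm\rbrace$. We conclude by (T2), since $Z\subset X^*$ is compact.
\end{itemize}

Merge consecutive slides in the given chains. From any subsequence we can extract a further one in which the chains are made of a fixed number of pieces of type (a), (b) or (c), with converging extremities.

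Suppose that some limit piece is degenerate. The origin of the first such piece is reached by a chain from $z\notin N^-$, so it is not in $A^-$. This piece therefore ends in $A^+$. By Step 1, every limit piece that starts in $N^+$ ends in $N^+$. Hence $z'\in N^+$, a contradiction. So type (c) does not occur and all limit pieces are steps, which proves Step 2.

\medskip

\emph{Step 3: the Lyapunov function.} Steps 1 and 2, applied to chains starting in $A^+$, show that $N^+$ is closed. So is $N^-$. Write $z\preceq z'$ if $z\in N^-$, or $z'\in N^+$, or there is a chain from $z$ to $z'$. This relation is transitive by Step 1 and closed by Step 2. It is preserved by $C$ and reversed by $\sigma$.

Choose a dense sequence $(f_i)_{i\geq1}$ in the space of continuous non-decreasing functions $N\to[0,1]$, and set
$$f(z)=\sum_{i\geq1}2^{-i}\int_C\big(f_i(cz)-f_i(c\sigma z)\big)\,\mathrm dc.$$
This function is continuous and $C$-invariant, and $f\circ\sigma=-f$. By Nachbin's theorem, $f(z)<f(z')$ whenever $z\preceq z'$ and $z'\not\preceq z$. For $z\in N^+$ we have $\sigma z\preceq z$ and $z\not\preceq\sigma z$. Hence $f>0$ on $N^+$ and $f<0$ on $N^-$.

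We claim that for a jump, or a slide with $v>0$, from $z$ to $z'$:
\begin{equation}\label{eq:strict}
f(z)\geq0\quad\Longrightarrow\quad f(z')>0.
\end{equation}
Here $z\notin N^-$, and we may assume that $z'\notin N^+$. Then neither point lies in $N^+\cup N^-$. It suffices to show that $z'\not\preceq z$. Otherwise our step is part of a closed chain based at $z$. If this chain contains a jump, its iterates contradict Step 2. If not, $z$ is fixed by some $\psi_v$ with $v>0$, so $z\in K_{\eta(\pm1)}\subset N^\pm$, which is again a contradiction.

\medskip

\emph{Step 4: the half-space.} For $b\in B$, the function $v\mapsto f(\psi_vb)$ is negative near $-\infty$ and positive near $+\infty$. By \eqref{eq:strict} it has exactly one zero $u_0(b)$. The graph of $u_0$ is the compact set $f^{-1}(0)$, so $u_0$ is continuous. It is also odd and $C$-invariant. We have
$$\Hs^\circ(u_0)=\lbrace f\circ\pr>0\rbrace,\qquad\Hs(u_0)=\lbrace f\circ\pr\geq0\rbrace\cup K_{p^+}\cup K_{p^-}.$$
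In particular $V\cup K_{E'}\subset\Hs^\circ(u_0)$.

Let $a\in\Hs(u_0)$ and $q\in Q$. Since $a\notin\sigma K_{E'}$, we have $qa\in X^*$. If $a\in X^*$, then $qa\in\Hs^\circ(u_0)$ by \eqref{eq:strict}. Otherwise $qa\in K_{E'}\subset\Hs^\circ(u_0)$. So $V\cup Q\Hs(u_0)$ is disjoint from $\sigma\Hs(u_0)$.

The compact sets $\Hs(u_0-\epsilon)$ decrease to $\Hs(u_0)$ as $\epsilon\to0^+$. Hence $V\cup Q\Hs(u_0-\epsilon)$ is disjoint from $\sigma\Hs(u_0-\epsilon)$ for some $\epsilon>0$. By approximation and averaging there is a smooth, odd, $C$-invariant function $u$ with $|u-u_0|<\epsilon$. It has the required properties, as $\Hs(u)\subset\Hs(u_0-\epsilon)$.
\end{proof}

\section{Walls in the domain of discontinuity.}\label{sec:walls}

In this section we fix a $\Theta$-positive representation $\rho$ with limit map $\xi$, and we cut $\Omega_\rho$ along hypersurfaces that fiber over geodesics.

Choose a non-separating simple closed geodesic in $S$. Let $\mathcal L$ be the set of its lifts to $\Hyp$, with both orientations. It consists of two $\Gamma$-orbits, exchanged by $\ell\mapsto\bar\ell$. We write $\Gamma_\ell$ for the stabilizer of $\ell$. These geodesics cut $\Hyp$ into closed convex regions, which are all translates of one region $Y$, with stabilizer $\Gamma_Y$. Let $\partial Y\subset\mathcal L$ be the set of boundary geodesics of $Y$, oriented so that the arcs $I_\ell$ are pairwise disjoint. It consists of two $\Gamma_Y$-orbits. The limit set of $\Gamma_Y$ is
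$$\Lambda=\partial\Hyp\setminus\bigcup_{\ell\in\partial Y}\inte I_\ell.$$

\subsection{Markings and walls.}\label{subsec:mark}

Let $\ell\in\mathcal L$, let $\gamma$ be the generator of $\Gamma_\ell$ that translates towards $\ell^+$, and let $k\in\Fr(\ell)$. In this subsection we only use that $\rho(\gamma)$ preserves the coset $\Fr(\ell)$, and that its positive powers are $(kp^+,kp^-)$-contracting. The open set $X_\ell=kX^*$ and the flow $k\phi_rk^{-1}$ on it do not depend on $k$.

\begin{defn}
A \emph{marking} of $\ell$ is a pair of smooth $\Gamma_\ell$-equivariant maps
$$\mu_\ell:\ell\to\Fr(\ell)/C,\qquad\theta_\ell:X_\ell\to\ell,$$
such that $\theta_\ell$ restricts to an orientation preserving diffeomorphism on each flow line.
\end{defn}

\begin{lem}\label{lem:mark}
Markings exist. Moreover, suppose that $\rho_t(\gamma)$ and $k_t$ depend smoothly on $t\in[0,1]$, and that $(\rho_{t_n}(\gamma)^{m_n})$ is $(k_tp^+,k_tp^-)$-contracting whenever $t_n\to t$ and $m_n\to+\infty$. Then any two markings for $t=0$ and $t=1$ are joined by a smooth family of markings.
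\end{lem}

\begin{proof}
After conjugating we may assume that $k_t=1$, so that $A_t=\rho_t(\gamma)\in L_D$. A family of maps $\mu_\ell$ is a section of a bundle over $[0,1]\times\ell/\Gamma_\ell$ with fiber $L_D/C$. By (P3) such sections exist, with any prescribed boundary values.

Identify $\ell$ with $\R$ so that $\gamma$ acts by $s\mapsto s+1$. The function $|\tau\circ A_t-\tau|$ descends to $N$, so it is less than a constant $c$ for all $t$. Let $\beta:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ near $-\infty$ and to $1$ near $+\infty$, with $\beta'>0$ on $[-c,c]$. Set
$$\theta^t(a)=\sum_{m\in\mathbb Z}\Big(\beta\big(\tau(A_t^{-m}a)\big)-\mathbf 1_{m\leq0}\Big).$$
By (T2), $\tau(A_t^ma)\to\pm\infty$ as $m\to\pm\infty$, locally uniformly in $(t,a)$. So the sum is locally finite, and $\theta^t(A_ta)=\theta^t(a)+1$. Every orbit of $A_t$ meets $\lbrace|\tau|\leq c\rbrace$, so $\theta^t$ has positive derivative along the flow. By monotone convergence it tends to $\pm\infty$ at the ends of each flow line. Finally the conditions on $\theta^t$ are convex, so we can interpolate with prescribed maps at $t=0$ and $t=1$.
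\end{proof}

Fix a marking. For $a\in X_\ell$, let $g_\ell(a)$ be any element of the coset $\mu_\ell(\theta_\ell(a))$, and set $\nu_\ell(a)=g_\ell(a)^{-1}a\in X^*$. This point is well defined up to $C$. For a smooth $C$-invariant function $u:B\to\R$ we define
$$\Hs_\ell(u)=\lbrace a\in X_\ell\mid\nu_\ell(a)\in\Hs(u)\rbrace,\qquad\Hs^\circ_\ell(u)=\lbrace a\in X_\ell\mid\nu_\ell(a)\in\Hs^\circ(u)\rbrace.$$
The \emph{wall} is the difference $W_\ell(u)=\Hs_\ell(u)\setminus\Hs_\ell^\circ(u)$.

If we compute $\nu_\ell$ with a smooth lift of $\mu_\ell$ to $G$, then $(\pr\circ\nu_\ell,\theta_\ell)$ is a diffeomorphism $X_\ell\to N\times\ell$. Hence $\Gamma_\ell$ acts properly and cocompactly on $X_\ell$, and $\Hs_\ell(u)$ is a smooth submanifold of codimension $0$, closed in $X_\ell$, with boundary $W_\ell(u)$.

Consider the principal $C$-bundle $P_\ell=\lbrace(s,g)\in\ell\times G\mid g\in\mu_\ell(s)\rbrace$. We get a $\Gamma_\ell$-equivariant diffeomorphism
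\begin{equation}\label{eq:omega}
\omega_{\ell,u}:P_\ell\times_CB\longrightarrow W_\ell(u),
\end{equation}
which sends $[s,g,b]$ to the point of the flow line through $g\psi_{u(b)}b$ at which $\theta_\ell=s$.

\subsection{Disjoint walls.}

Choose a marking of one element of $\mathcal L$. Extend it to all of $\mathcal L$ by equivariance and by the rules $\mu_{\bar\ell}=\mu_\ell\,\sigma$ and $\theta_{\bar\ell}=\theta_\ell$. If $u$ is odd, then $X_\ell$ is the disjoint union of $\Hs^\circ_\ell(u)$, $\Hs^\circ_{\bar\ell}(u)$ and $W_\ell(u)=W_{\bar\ell}(u)$. Moreover $\sigma\psi_{u(b)}b=\psi_{u(\sigma b)}\sigma b$, so that
\begin{equation}\label{eq:glue}
\omega_{\bar\ell,u}[s,g\sigma,b]=\omega_{\ell,u}[s,g,\sigma b].
\end{equation}

\begin{prop}\label{prop:walls}
There is a smooth, odd, $C$-invariant function $u$ such that:
\begin{itemize}
\item[(i)] $K_{\xi(x)}\subset\Hs^\circ_\ell(u)$ for all $\ell\in\mathcal L$ and $x\in\inte I_\ell$;
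\item[(ii)] if $\ell_n\in\mathcal L$ and the arcs $I_{\ell_n}$ shrink to a point $x$, then the sets $\Hs_{\ell_n}(u)$ accumulate only on $K_{\xi(x)}$;
\item[(iii)] the sets $\Hs_\ell(u)$ for $\ell\in\partial Y$ are pairwise disjoint.
\end{itemize}
\end{prop}

\begin{proof}
The group $\Gamma_\ell$ has a compact fundamental segment $J$ in $\inte I_\ell$. The set $K_{\xi(J)}$ is compact in $X_\ell$, so $g_\ell(a)$ stays in a compact subset of $\Fr(\ell)$ for $a\in K_{\xi(J)}$. By equivariance there is a compact set $E\subset D$ such that $\nu_\ell(a)\in K_E$ for all $\ell\in\mathcal L$, $x\in\inte I_\ell$ and $a\in K_{\xi(x)}$.

Let $V$ be given by Lemma \ref{lem:stable}, and set
$$T_\ell=X\setminus\lbrace a\in X_\ell\mid\nu_{\bar\ell}(a)\in\inte V\rbrace.$$
This is an equivariant family of compact sets, and $T_\ell\cap K_{\xi(x)}=\emptyset$ for $x\notin I_\ell$. Any odd function $u$ with $V\subset\Hs^\circ(u)$ satisfies (i), and also $\Hs_\ell(u)\subset T_\ell$.

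\medskip

We prove (ii) for the larger sets $T_{\ell_n}$. After extraction, $\ell_n=\gamma_n\ell$ for a fixed $\ell$. We choose $\gamma_n$ in its coset modulo $\Gamma_\ell$ so that the projection of $\gamma_n^{-1}o$ to $\ell$ is bounded. The distance from $\gamma_n^{-1}o$ to $\ell$ tends to infinity, and for large $n$ this point lies on the side of $\ell$ opposite to $I_\ell$. After a further extraction $\gamma_n^{-1}o\to y\notin I_\ell$. Since $\gamma_nI_\ell\to x$, we get $\gamma_no\to x$. Now $T_\ell$ misses $K_{\xi(y)}$, so $T_{\ell_n}=\rho(\gamma_n)T_\ell$ accumulates only on $K_{\xi(x)}$, by \eqref{eq:anosov} and (T2).

\medskip

Next, only finitely many $\Gamma_Y$-orbits of pairs $\ell\neq\ell'$ in $\partial Y$ satisfy $T_\ell\cap T_{\ell'}\neq\emptyset$. Indeed, fix $\ell$. Modulo $\Gamma_\ell$ we may assume that $I_{\ell'}$ meets a fixed compact arc disjoint from $I_\ell$. From infinitely many such arcs $I_{\ell'}$ we can extract a sequence shrinking to a point $x\notin I_\ell$. The corresponding sets $T_{\ell'}$ accumulate only on $K_{\xi(x)}$, so they eventually miss $T_\ell$.

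For $\ell\neq\ell'$ in $\partial Y$, the set $T_\ell\cap T_{\ell'}$ is compact and contained in $X_\ell\cap X_{\ell'}$. Therefore
$$Q=\big\lbrace(g_\ell(a)\sigma)^{-1}g_{\ell'}(a)\ \big|\ \ell\neq\ell'\in\partial Y,\ a\in T_\ell\cap T_{\ell'}\big\rbrace$$
is compact, where all choices of representatives are allowed. Since $I_{\ell'}\subset\inte I_{\bar\ell}$, Lemma \ref{lem:frames} gives $Q\subset G^+$.

Let $u$ be given by Proposition \ref{prop:half} for $V$ and $Q$. Then (i) and (ii) hold. Suppose that $a\in\Hs_\ell(u)\cap\Hs_{\ell'}(u)$ with $\ell\neq\ell'$ in $\partial Y$. Then $a\in T_\ell\cap T_{\ell'}$, so $\sigma^{-1}\nu_\ell(a)\in Q\,\nu_{\ell'}(a)\subset\Hs^\circ(u)$. But $\sigma^{-1}\nu_\ell(a)$ lies in $\sigma\Hs(u)$, the complement of $\Hs^\circ(u)$. This proves (iii).
\end{proof}

We fix this function $u$, and we define
\begin{equation}\label{eq:piece}
\Omega_Y=X\setminus\Big(K_{\xi(\Lambda)}\cup\bigcup_{\ell\in\partial Y}\Hs^\circ_\ell(u)\Big),\qquad\Omega_{\gamma Y}=\rho(\gamma)\Omega_Y.
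\end{equation}

\begin{cor}\label{cor:tiling}
The set $\Omega_Y$ is a submanifold of codimension $0$ of $\Omega_\rho$, whose boundary is the disjoint union of the walls $W_\ell(u)$ for $\ell\in\partial Y$. The pieces $\Omega_{\gamma Y}$ cover $\Omega_\rho$. The pieces of two distinct regions are disjoint, unless the regions share a geodesic $\ell$. In that case the pieces meet exactly along $W_\ell(u)$, and lie on its two sides.
\end{cor}

\begin{proof}
By (i), $\Omega_Y$ and all the walls lie in $\Omega_\rho$. By (ii), the family $(\Hs_\ell(u))_{\ell\in\partial Y}$ is locally finite in $\Omega_\rho$. With (iii) this proves the first sentence.

Consider a path from $Y$ without backtracking in the tree of regions. It crosses geodesics $\ell_1,\ell_2,\dots$, which we orient so that $\ell_1\in\partial Y$ and $I_{\ell_{i+1}}\subset I_{\ell_i}$. Applying (iii) to $\bar\ell_i$ and $\ell_{i+1}$, we get $\Hs_{\ell_{i+1}}(u)\cap\Omega_\rho\subset\Hs^\circ_{\ell_i}(u)$. The piece reached after $k$ crossings lies in $\Hs_{\ell_k}(u)$, whereas $\Omega_Y\subset\Hs_{\bar\ell_1}(u)$. This gives the statements on intersections.

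Finally let $a\in\Omega_\rho$. If $a\notin\Omega_Y$, then $a\in\Hs^\circ_{\ell_1}(u)$ for some $\ell_1\in\partial Y$. We cross $\ell_1$ and repeat. There is no backtracking, as $a\notin\Hs^\circ_{\bar\ell_1}(u)$. If the process did not stop, the arcs $I_{\ell_n}$ would shrink to a point $x$, and (ii) would give $a\in K_{\xi(x)}$. So $a$ lies in some piece.
\end{proof}

\section{Fibered domains for positive representations.}

In this section we deform the piece $\Omega_Y$, together with its fibered boundary, to the piece $\pi^{-1}(Y)$ of the model domain. We then glue the translates of $\Omega_Y$ back together.

\subsection{Deformation of the free subgroup.}

We use a Schottky presentation of $\Gamma_Y$, as Burelle and Treib do in \cite{BT1,BT2}. Deformations of positive representations of surfaces with boundary are studied in general in \cite{GRW}.

\begin{lem}\label{lem:deform}
There are a smooth path of representations $\rho_t:\Gamma_Y\to G$ and $\rho_t$-equivariant positive maps $\xi_t:\Lambda\to\F_\Theta$, with $\xi_t(x)$ continuous on $[0,1]\times\Lambda$, such that:
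\begin{itemize}
\item[(i)] $\rho_0$ and $\xi_0$ are the restrictions of $\rho$ and $\xi$, whereas $\xi_1=\eta_{|\Lambda}$ and $\rho_1(\gamma)\in\iota(\gamma)C$ for all $\gamma\in\Gamma_Y$;
\item[(ii)] if $t_n\to t$, $\gamma_no\to x\in\Lambda$ and $\gamma_n^{-1}o\to y\in\Lambda$, then $(\rho_{t_n}(\gamma_n))$ is $(\xi_t(x),\xi_t(y))$-contracting;
\item[(iii)] the action $\gamma\cdot(t,a)=(t,\rho_t(\gamma)a)$ of $\Gamma_Y$ is free, proper and cocompact on the open set $\mathbf\Omega=\lbrace(t,a)\in[0,1]\times X\mid a\notin K_{\xi_t(\Lambda)}\rbrace$.
\end{itemize}
\end{lem}

\begin{proof}
The group $\Gamma_Y$ is a Fuchsian Schottky group. Let $\mathcal E$ consist of a Schottky basis and its inverses. There are oriented geodesics $(m_e)_{e\in\mathcal E}$ with pairwise disjoint arcs $I_{m_e}$ such that $e\cdot\bar m_{e^{-1}}=m_e$. The set $\Lambda$ is identified with the set of infinite reduced words: the word $e_1e_2\cdots$ corresponds to the intersection of the arcs $e_1\cdots e_{n-1}I_{m_{e_n}}$.

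On the finite set of endpoints of the $m_e$, join $\xi$ to $\eta$ by a smooth path of positive maps. Choose frames $k_e^t$ of $m_e$ along this path, smoothly in $t$. For $e$ in the basis we choose a smooth path
\begin{equation}\label{eq:gen}
\rho_t(e)\in k_e^t\,L_D\,(k^t_{e^{-1}}\sigma)^{-1}.
\end{equation}
The right-hand side contains $\rho(e)$ for $t=0$, and $\iota(e)C$ for $t=1$. Every component of $L_D$ meets $C$ by (P3), so the path can go from $\rho(e)$ to a point of $\iota(e)C$. This defines $\rho_t$, and \eqref{eq:gen} then holds for all $e\in\mathcal E$.

For a reduced word $\gamma=e_1\cdots e_n$, set
$$D_t(\gamma)=\rho_t(e_1\cdots e_{n-1})k^t_{e_n}\cD=k^t_{e_1}q_1\cdots q_{n-1}\cD,\qquad q_i=(k^t_{e_i})^{-1}\rho_t(e_i)k^t_{e_{i+1}}.$$
By \eqref{eq:gen} and Lemma \ref{lem:frames}, the $q_i$ lie in a fixed compact set $Q\subset G^+$. So the sets $D_t(\gamma)$ decrease along reduced words. Their diameters tend to $0$ with $n$, uniformly in $t$ and $\gamma$. This follows from Lemma \ref{lem:contr} applied to $q_1\cdots q_{n-2}$, because the compact set $Q\cD$ is transverse to $\cDv$.

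We define $\xi_t(e_1e_2\cdots)$ as the point $\bigcap_nD_t(e_1\cdots e_n)$. This is continuous in both variables and $\rho_t$-equivariant. For $t=0$ the element $\rho_t(e_1\cdots e_{n-1})k^t_{e_n}$ is a frame of $e_1\cdots e_{n-1}m_{e_n}$ with respect to $\xi$, so $\xi_0=\xi_{|\Lambda}$. In the same way $\xi_1=\eta_{|\Lambda}$.

For $e\neq e'$ we have $D_t(e')\subset k^t_eD^\vee$, which is transverse to $D_t(e)$. By equivariance, $\xi_t$ sends distinct points to transverse flags. Since $\xi_0$ is positive and positive tuples form a component, every $\xi_t$ is positive.

The element $\rho_t(e_1\cdots e_n)$ sends the open set $k^t_{e_n^{-1}}D^\vee$ into $D_t(e_1\cdots e_n)$. Applying this to $\gamma_n$ and $\gamma_n^{-1}$, along subsequences with constant first and last letters, we obtain (ii) from Section \ref{subsec:contr}.

\medskip

By (ii) and (T2) the action on $\mathbf\Omega$ is proper. It is free since $\Gamma_Y$ is torsion-free. The compact sets $\mathbf K_e=\lbrace(t,a)\mid a\in K_{\xi_t(\Lambda\cap I_{m_e})}\rbrace$ are pairwise disjoint, and $e^{-1}\mathbf K_e$ misses $\mathbf K_{e^{-1}}$. Choose compact neighborhoods $\mathbf V_e$ of them with the same two properties.

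Suppose that the orbit of $(t,a)$ stays in $\bigcup_e\mathbf V_e$. Define $e_{n+1}$ inductively by $\gamma_n^{-1}(t,a)\in\mathbf V_{e_{n+1}}$, where $\gamma_n=e_1\cdots e_n$. We get an infinite reduced word $x$. Pass to a subsequence along which $e_n=e$ is constant and $\gamma_n^{-1}o$ converges to a point $y$, which lies in $I_{m_{e^{-1}}}$. The points $\gamma_n^{-1}(t,a)$ avoid $\mathbf V_{e^{-1}}$, so $\rho_t(\gamma_n)^{-1}a$ does not accumulate on $K_{\xi_t(y)}$. By (T2), $a\in K_{\xi_t(x)}$.

Thus every orbit in $\mathbf\Omega$ meets the complement of $\bigcup_e\inte\mathbf V_e$, which is a compact subset of $\mathbf\Omega$.
\end{proof}

\subsection{Deformation of the walls.}

For $\ell\in\partial Y$, let $\Fr_t(\ell)$ be the set of frames with respect to $\xi_t$. The flags $\xi_t(\ell^\pm)$ are attracting fixed points of the images of the two generators of $\Gamma_\ell$. These elements act as linear contractions in the affine charts centered at these flags. By the implicit function theorem $\xi_t(\ell^\pm)$, and hence $\Fr_t(\ell)$, is smooth in $t$. Section \ref{subsec:mark} therefore applies to $\rho_t$, and we add a superscript $t$ to its notations.

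For $t=0$ we keep the markings of Section \ref{sec:walls}. For $t=1$ we use the markings defined by
$$\mu^1_\ell(ho)=\iota(h)C,\qquad\theta^1_\ell(\iota(h)a)=h\phi_{\tau(a)}o,$$
for all $h\in\SL(2,\R)$ with $h\ell_0=\ell$ and all $a\in X^*$. By Lemma \ref{lem:mark} we can join them by smooth families of markings, equivariantly under $\Gamma_Y$.

For $t=1$ and the zero function, $\Hs^1_\ell(0)$ is the union of $K_{\eta(\inte I_\ell)}$ and of the preimage under $\pi$ of the closed half-plane bounded by $\ell$ and $I_\ell$. These sets are pairwise disjoint. Since $\tau_{|B}=0$, we also have
\begin{equation}\label{eq:end}
\omega^1_{\ell,0}[s,g,b]=gb.
\end{equation}

For intermediate values of $t$ we keep the walls disjoint by pushing them outwards.

\begin{lem}\label{lem:push}
If the constant $R$ is large enough, then for all $t\in[0,1]$ the sets $\Hs^t_\ell(R)$, $\ell\in\partial Y$, are pairwise disjoint and miss $K_{\xi_t(\Lambda)}$.
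\end{lem}

\begin{proof}
The sets $\mathbf H_\ell(R)=\lbrace(t,a)\mid a\in\Hs^t_\ell(R)\rbrace$ are compact modulo $\Gamma_\ell$. They decrease to the set $\mathbf H_\ell$ defined by the condition $\nu^t_\ell(a)\in K_{\eta((0,\infty))}$. If $(t,a)\in\mathbf H_\ell$, then $a\in K_{gD}$ for $g\in\Fr_t(\ell)$. The set $g\cDv$ contains $\xi_t(\Lambda)$. By Lemma \ref{lem:frames}, it also contains $g'D$ for every frame $g'$ of another element of $\partial Y$. By \eqref{eq:transv} and (T1), the sets $\mathbf H_\ell$ are pairwise disjoint and contained in $\mathbf\Omega$.

Let $\ell_1,\ell_2$ represent the two $\Gamma_Y$-orbits in $\partial Y$. The covering map
$$\mathbf\Omega/\Gamma_{\ell_1}\sqcup\mathbf\Omega/\Gamma_{\ell_2}\longrightarrow\mathbf\Omega/\Gamma_Y$$
is injective on the compact set $\bigsqcup_i\mathbf H_{\ell_i}/\Gamma_{\ell_i}$, hence on an open neighborhood of it. For $R$ large this neighborhood contains $\bigsqcup_i\mathbf H_{\ell_i}(R)/\Gamma_{\ell_i}$, which proves the lemma.
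\end{proof}

\subsection{The principal bundle.}\label{subsec:P}

Let $\Gamma_Y$ act on $[0,1]\times Y\times G$ by $\gamma\cdot(t,y,g)=(t,\gamma y,\rho_t(\gamma)g)$. The quotient is a principal $G$-bundle over $[0,1]\times Y/\Gamma_Y$. Over the boundary geodesics, the bundles $P^t_\ell$ form a reduction of it to $C$. Choose a connection that preserves this reduction. Parallel transport from $t=0$ to $t=1$ is an automorphism $j$ of the $G$-bundle $Y\times G$. It intertwines $\rho_0$ with $\rho_1$, and sends $P^0_\ell$ to $P^1_\ell$. We set
$$H_Y=\lbrace(ho,h)\mid h\in H,\ ho\in Y\rbrace,\qquad P_Y=j^{-1}(H_Y).$$
These are principal $H_o$-bundles over $Y$, invariant under $\rho_1$ and $\rho_0$ respectively.

Over $\ell\in\partial Y$ the bundle $P_Y$ equals $P^0_\ell H_o$. This is also $P^0_{\bar\ell}H_o$, since $\sigma\in H_o$. So the translates of $P_Y$ under $\Gamma$ fit together into a $\rho$-invariant principal $H_o$-bundle $\widetilde P\subset\Hyp\times G$. Its quotient $P\to S$ is a continuous reduction of the flat bundle of $\rho$. We make it a smooth bundle by gluing along collars.

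The construction of $P$ only involves the path $(\rho_t,\xi_t)$, the maps $\mu^t_\ell$ and the connection. All of these can be chosen independently of $X$.

\subsection{The fibration.}

\begin{thm}\label{thm:main}
Let $\rho:\Gamma\to G$ be a $\Theta$-positive representation, and let $P\to S$ be the bundle of Section \ref{subsec:P}. For every closed $G$-manifold $X$ with a balanced thickening, with model fiber $B$, there is a $\Gamma$-equivariant diffeomorphism
$$\Omega_\rho\longrightarrow\widetilde P\times_{H_o}B.$$
In particular $\Omega_\rho/\rho(\Gamma)$ is diffeomorphic to the fiber bundle $P\times_{H_o}B$ over $S$.
\end{thm}

\begin{proof}
Let $u$ be given by Proposition \ref{prop:walls}, and let $R\geq\max|u|$ be as in Lemma \ref{lem:push}. Consider a smooth path $\lambda\mapsto(t_\lambda,u_\lambda)$, $\lambda\in[0,1]$, that runs through the three affine segments
$$(0,u)\longrightarrow(0,R)\longrightarrow(1,R)\longrightarrow(1,0).$$
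For each $\lambda$, the sets $\Hs^{t_\lambda}_\ell(u_\lambda)$, $\ell\in\partial Y$, are pairwise disjoint and miss $K_{\xi_{t_\lambda}(\Lambda)}$. On the first segment this holds because they are contained in the sets $\Hs^0_\ell(u)$. On the second it is Lemma \ref{lem:push}. On the third it holds because they are contained in the sets $\Hs^1_\ell(0)$.

Let $\Omega(\lambda)$ be the complement in $X\setminus K_{\xi_{t_\lambda}(\Lambda)}$ of the interiors of these sets. By \eqref{eq:piece} we have $\Omega(0)=\Omega_Y$, whereas
$$\Omega(1)=\pi^{-1}(Y)=H_Y\times_{H_o}B.$$

By Lemma \ref{lem:deform}(iii), the quotients of $X\setminus K_{\xi_{t_\lambda}(\Lambda)}$ form a smooth proper family of closed manifolds. The manifold $\Omega(\lambda)/\Gamma_Y$ is obtained by removing the interiors of two disjoint compact submanifolds of codimension $0$, which vary smoothly with $\lambda$. So the manifolds $\Omega(\lambda)/\Gamma_Y$ form a smooth proper family of manifolds with boundary.

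The maps \eqref{eq:omega} and the parallel transport in the bundles $P^t_\ell$ trivialize the family of boundaries. This gives a lift of $\partial/\partial\lambda$ along the boundaries, tangent to their union. Extend it to a lift on the whole family by a partition of unity. Its flow lifts to a $\Gamma_Y$-equivariant diffeomorphism $\Omega(0)\to\Omega(1)$. We compose it with the map induced by $j^{-1}$, and obtain a $\Gamma_Y$-equivariant diffeomorphism
$$\Phi_Y:\Omega_Y\longrightarrow P_Y\times_{H_o}B.$$
By construction and by \eqref{eq:end}, for $\ell\in\partial Y$ and $(s,g)\in P^0_\ell$ we have
$$\Phi_Y\big(\omega_{\ell,u}[s,g,b]\big)=[s,g,b].$$

Define $\Phi_{\gamma Y}$ on $\Omega_{\gamma Y}$ by equivariance. In $\widetilde P\times_{H_o}B$ one has $[s,g\sigma,b]=[s,g,\sigma b]$. So by \eqref{eq:glue} the two maps defined on each wall agree. By Corollary \ref{cor:tiling}, we obtain an equivariant homeomorphism $\Omega_\rho\to\widetilde P\times_{H_o}B$ that is a diffeomorphism on each piece.

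The induced homeomorphism between the compact quotients is a diffeomorphism after cutting them along two-sided hypersurfaces. By uniqueness of collars \cite[Chapter 8]{Hir}, an isotopy supported near the hypersurface turns it into a diffeomorphism. Lifting this isotopy gives the equivariant diffeomorphism.
\end{proof}

If $\rho(\gamma)\in\iota(\gamma)C$ for all $\gamma\in\Gamma$, the path $\rho_t$ and the maps $\mu^t_\ell$ can be chosen constant in $t$. Then $P=\rho(\Gamma)\backslash H$, and we recover the bundles described in \cite{Dav,AMTW}.

\section{Applications.}

In this section we specialize Theorem \ref{thm:main} to flag manifolds of $G$ and of larger groups.

\subsection{Geometric structures on fiber bundles.}

Suppose that $G$ is simple, center-free and different from $\PSL(2,\R)$. We say that a $(G,X)$-structure on a fiber bundle over $S$ has \emph{restricted holonomy} $\rho$ if its holonomy is the composition of $\rho$ with the map induced by the projection on fundamental groups.

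The group $H$ preserves a totally geodesic copy of $\Hyp$ in the symmetric space of $G$. Its tangent plane at $o$ is the \emph{$\Theta$-principal pencil}. Let $\Theta'\subset\Theta$ be a Weyl orbit of simple roots, and view $\F_{\tau_{\Theta'}}$ as an orbit in the visual boundary. The \emph{base} of the pencil is the set of points of this orbit whose direction from $o$ is orthogonal to the pencil.

\begin{cor}\label{cor:pencil}
Let $\mathcal B\subset\F_{\tau_{\Theta'}}$ be the base of the $\Theta$-principal pencil. Every $\Theta$-positive representation $\rho:\Gamma\to G$ is the restricted holonomy of a $(G,\F_{\tau_{\Theta'}})$-structure on the non-empty closed manifold $P\times_{H_o}\mathcal B$.
\end{cor}

\begin{proof}
Take $X=\F_{\tau_{\Theta'}}$, with the metric thickening defined by the direction of $(\phi_r)$. Davalo shows that it is balanced, and that minimizing Busemann functions on the totally geodesic plane defines a smooth $H$-equivariant map $\Omega_\eta\to\Hyp$ with fiber $\mathcal B$ \cite[Sections 7 and 8.2]{Dav}. He also shows that $\Omega_\eta$ is non-empty \cite[Section 8.4]{Dav}. We apply Theorem \ref{thm:main} with this map as $\pi$.
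\end{proof}

\begin{exmp}
Let $G=\SO_o(p,p+1)$ with $p\geq3$, and let $\Theta=\Theta'=\lbrace\alpha_1,\dots,\alpha_{p-1}\rbrace$. Then $X$ is the Grassmannian of isotropic planes of $\R^{p,p+1}$. Every representation in an exceptional component is the restricted holonomy of a structure modeled on $X$ on a fiber bundle over $S$, with fiber $\mathcal B$. This is the case left open in \cite[Section 1.3]{Dav}.
\end{exmp}

\subsection{Deformations in larger groups.}

Let $G'$ be a semi-simple Lie group, and let $\F'$ be a flag manifold of $G'$ equal to its opposite. We say that a homomorphism $G\to G'$ is \emph{compatible} with $\F'$ if there is an equivariant map $x\mapsto x'$ from $\F_\Theta$ to $\F'$ that preserves transversality, such that $(x,y)$-contracting sequences become $(x',y')$-contracting. The image in $G'$ of a $\Theta$-positive representation is then Anosov with respect to $\F'$.

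\begin{cor}\label{cor:large}
Let $\rho:\Gamma\to G$ be $\Theta$-positive, and let $G\to G'$ be compatible with $\F'$. Let $\rho':\Gamma\to G'$ lie in the connected component of $\rho$ in the space of representations that are Anosov with respect to $\F'$. For every balanced thickening of type $\F'$ in a flag manifold of $G'$, in the sense of \cite{KLPDod}, the quotient $\Omega_{\rho'}/\rho'(\Gamma)$ is diffeomorphic to the fiber bundle $P\times_{H_o}B$ over $S$.
\end{cor}

\begin{proof}
The family $(K_{x'})_{x\in\F_\Theta}$ satisfies (T1) and (T2), so Theorem \ref{thm:main} applies to $\rho$. The diffeomorphism type of the quotient is constant on connected components of Anosov representations, see \cite{GWDod,AMTW} and \cite[Section 7.4]{Dav}.
\end{proof}

By the Cartan decomposition, the inclusion of a simple group $G$ in its complexification is compatible with the complexification of $\F_\Theta$. So the corollary applies to all quasi-positive representations.

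It also applies to maximal representations into a simple Hermitian group $G'$ that is not of tube type, with $\F'$ the Shilov boundary. Such a representation preserves a maximal subdomain of tube type, and is positive as a representation into its stabilizer $G$ \cite[Theorems 5 and 8]{BIW}. This stabilizer is an almost direct product of a group of tube type and of a connected compact group. The inclusion is compatible because $G$ and $G'$ have a common Cartan subspace.

\begin{exmp}
Let $G=\Sp(2n,\R)$ and $X=\mathbb{CP}^{2n-1}$, with $K_x=\mathbb P(x\otimes\C)$ for a Lagrangian $x$. Write $\C^{2n}=\R^2\otimes\C^n$, with $\iota$ acting on the first factor. Then $\Omega_\eta$ is the set of $\R$-independent pairs of vectors of $\C^n$, modulo $\C^*$. The real Gram matrix of a pair, up to scale, defines an equivariant map $\pi$. So $B=V_2(\R^{2n})/\mathrm U(1)$, where $V_2(\R^{2n})$ is the Stiefel manifold of orthonormal pairs. For $n=2$, the complex threefolds associated to the Gothen components, and to their Anosov deformations in $\Sp(4,\C)$, are therefore smooth bundles over $S$ with fiber $V_2(\R^4)/\mathrm U(1)$.
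\end{exmp}

\end{document}
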